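\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\slt}{\mathfrak{sl}(2)}
\newcommand{\cat}{\mathscr{C}}
\newcommand{\Sk}{\mathscr{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
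\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{Volumes and stretch factors from the Hermitian TQFT of quantum $\slt$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vp$ be a pseudo-Anosov map whose singular points are marked, which fixes a marked point, and for which $\det(1-\vp_*)$ is odd. We prove a volume conjecture for its action in the non-semisimple Hermitian TQFT of unrolled quantum $\slt$. For an open set of cone angles adjacent to those of the singular Sol structure, the trace of $\vp$ grows exponentially with the level, at a rate given by the volume of a $\PSL$-representation of the mapping torus. In genus zero the spectral radius grows at the same rate. In every genus the spectral radius determines the stretch factor.
\end{abstract}

\maketitle

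\section{Introduction}

The non-semisimple TQFT of Blanchet, Costantino, Geer and Patureau-Mirand \cite{BCGP} is built from the unrolled quantum group of $\slt$ at $q=e^{\pi i/r}$. Geer, Lauda, Patureau-Mirand and Sussan \cite{GLPS} showed that it is Hermitian when the colors are real, so that mapping classes act by indefinite unitary matrices. Such matrices may have eigenvalues off the unit circle, and one would like to know what these eigenvalues measure. It was asked in \cite[Questions 1.7 and 6.14]{BCGP} whether the spectrum of a pseudo-Anosov map, as $r\to\infty$, is related to its stretch factor or to the volume of its mapping torus. We show that it is related to both.

For the semisimple theories, stretch factors have been recovered for the four-holed sphere \cite{AMU}, the one-holed torus \cite{Sa}, and certain braids \cite{EJ}. On closed surfaces, even the infinite order of pseudo-Anosov maps was established only recently, and for a special subgroup \cite{De}. Volume asymptotics are known for explicit families, such as tetrahedral graphs \cite{CM}, the figure-eight knot complement with cone angles \cite{PW}, and certain Dehn fillings of fundamental shadow links \cite{MWYY,Sh}. Those proofs start from an explicit state sum. Our argument applies to a general pseudo-Anosov map and never computes the potential function.

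Let $\Sigma$ be a closed oriented surface of genus $g$ with marked points $P=\{p_0,\dots,p_n\}$, $n\ge1$. Let $\vp$ be a pseudo-Anosov map of $(\Sigma,P)$ with stretch factor $\lambda$. We assume throughout that $\vp$ fixes $p_0$ and that $P$ contains the singular points of the invariant foliations. Let $k_i$ be the number of prongs at $p_i$, and let $Y$ be the mapping torus of $\vp$ on $\Sigma\setminus P$. Then $Y$ has a Sol metric with cone angles $\theta^\Sol=(k_i\pi)$.

A color $V_{\alpha_i}$ at $p_i$ corresponds to the cone angle $\theta_i=2\pi\alpha_i/r$. The state space vanishes unless
\[
\area(\theta)=\sum_i(k_i\pi-\theta_i)
\]
is positive. This is the area of a hyperbolic surface with cone angles $\theta$. Write $\V_r(\vp)$ for the action of $\vp$ at odd level $r$, $\spr$ for spectral radius, and $\vp_*$ for the action on $H_1(\Sigma)$. Our main result is the following; see Theorem \ref{T:vol} for the precise statement.

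\begin{theo*}
Suppose $\det(1-\vp_*)$ is odd. For generic $\theta$ near $\theta^\Sol$ with $\area(\theta)>0$,
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log|\tr\V_r(\vp)|=|\Vol(\rho_\theta)|>0,
\]
where $\rho_\theta\colon\pi_1(Y)\to\PSL$ deforms the affine holonomy of the Sol structure and sends the meridians to rotations by the angles $\theta_i$. If $g=0$, the same holds with the spectral radius in place of the trace.
\end{theo*}

The parity hypothesis is vacuous in genus zero, so every pseudo-Anosov braid is covered once its singular points are marked. It also holds for the monodromy of every hyperbolic fibered knot in $S^3$. The stretch factor appears as the derivative of the growth rate at the Sol point.

\begin{theo*}
Under the same hypothesis, the exponential growth rate $\frac{4\pi}{r}\log\spr\V_r(\vp)$, divided by $\area(\theta)$, tends to $\log\lambda$ as $\theta\to\theta^\Sol$.
\end{theo*}

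We stress what is not proved. The neighborhood of $\theta^\Sol$ depends on $\vp$, and we do not reach the angles $\theta=0$ of the complete structure. So the questions of \cite{BCGP} remain open for the Kashaev color $V_0$ and for unmarked surfaces. Also, $\Vol(\rho_\theta)$ is the volume of a representation. Hyperbolic cone structures degenerating to Sol are constructed in \cite{HPS} for torus bundles and in \cite{Ko} for orientable foliations. We neither use nor extend those results.

The proof has three steps. First, we use arcs in the stated skein algebra to write $\V_r(\vp)$ as a deformed symmetric power of a Magnus matrix. This is a skein theoretic counterpart of the homological models of \cite{La,Ma,BPS,DM}. Second, we show that a dominant eigenvalue survives the deformation, using a reproducing formula in the spirit of \cite{Sj}. Third, we show that normalized traces converge to a character of the skein algebra, hence to a representation, and we integrate Schl\"afli's formula. The last step makes rigorous, in our range, the picture proposed in \cite{Gu}. The use of the orientation character goes back to \cite{BB,EJ}. For the colored Jones function near the abelian connection, see \cite{GL}.

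\section{The TQFT from unrolled quantum $\slt$}\label{S:tqft}

This section collects the facts we need from \cite{BCGP,GLPS}. Let $r\geq3$ be odd and write $q^x=e^{\pi ix/r}$. Let $\cat$ be the ribbon category of weight modules of \cite[Section 2]{GLPS}.

For $\alpha\in\R\setminus\Z$, the module $V_\alpha$ is simple and projective, with weights $\alpha+r-1,\alpha+r-3,\dots,\alpha-r+1$. The modules whose weights are congruent to $\alpha$ modulo $2$ form a semisimple category. The two-dimensional module $S_1$ satisfies the Kauffman bracket relations with variable $q^{1/2}$. An $S_1$-colored meridian of a $V_\alpha$-colored strand acts by $q^\alpha+q^{-\alpha}$.

Put $N=2g+n$. Color $p_i$ by $V_{\alpha_i}$, where $\sum\alpha_i\in2\Z$, and choose $\omega\in H^1(\Sigma\setminus P;\R/2\Z)$ with value $\alpha_i$ around $p_i$. Let $\V(\alpha,\omega)$ be the state space, that is, the degree zero part of the graded space of \cite{BCGP}. We use three of its properties.
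\begin{enumerate}[(T1)]
\item The map induced by a cobordism is unchanged by skein relations on its ribbon graph.
\item By the Verlinde formula of \cite{BCGP}, $\dim\V(\alpha,\omega)$ is $r^g$ times the number of $(N-1)$-tuples in $\{1-r,3-r,\dots,r-1\}$ with sum $\sum\alpha_i$.
\item A mapping class preserving $\alpha$ and $\omega$ acts on $\V(\alpha,\omega)$, up to a scalar of modulus one, and preserves a non-degenerate Hermitian form \cite[Section 5]{GLPS}.
\end{enumerate}
Define the integer $m$ by
\begin{equation}\label{E:m}
\sum_i\alpha_i=(r-1)(N-1)-2m .
\end{equation}
By (T2), the dimension is $0$ for $m<0$ and is $r^g\binom{m+N-2}{m}$ for $0\le m<r$.

\begin{defi}\label{D:adm}
A vector $\theta\in\R^{n+1}$ is \emph{admissible} if it is constant on $\vp$-orbits, $\area(\theta)>0$, and $\theta_1,\dots,\theta_n\notin\pi\Z$. A \emph{sequence of decorations converging to $\theta$} is a $\vp$-invariant pair $(\alpha,\omega)$ for each odd $r$, such that $2\pi\alpha_i/r\to\theta_i$ and no non-empty subset of $\alpha_1,\dots,\alpha_n$ has rational sum. We write $\V_r(\vp)$ for the action of $\vp$ on $\V(\alpha,\omega)$.
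\end{defi}

Such sequences exist when $\det(1-\vp_*)\ne0$, since $\vp^*-1$ is then surjective on $H^1(\Sigma;\R/2\Z)$. The Euler--Poincar\'e formula gives $\sum k_i=2(N-1)$, so $m/r\to\area(\theta)/4\pi$.

\section{Skein theoretic preliminaries}

\subsection{The stated skein algebra}
Let $F$ be $\Sigma\setminus P$ with an open disc around $p_0$ removed. Fix a segment $I\subset\partial F$, and represent $\vp$ by a map fixing $\partial F$ pointwise. The group $\pi=\pi_1(F,I)$ is free of rank $N$. Put $H=H_1(F;\Z)$.

Let $\cR$ be the localization of $\Q[\kappa]$ at $\kappa=1$. Let $\Sk$ be L\^e's stated skein algebra \cite{Le} over $\cR$, with Kauffman variable $\kappa^2$. It is spanned by tangles in $F\times[0,1]$ whose endpoints lie over $I$, at distinct heights, and carry states $\pm$. It is a free $\cR$-module. The \emph{degree} of a tangle is half the sum of its states. A tangle is \emph{even} if its class in $H/2H$ is zero.

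At $\kappa=1$, the algebra $\Sk$ is the ring of functions on $\Hom(\pi,\mathrm{SL}_2)$, once a spin structure is chosen \cite{CL}. Stated arcs become matrix entries of holonomies, up to sign. The even part is the ring of functions on $\Hom(\pi,\mathrm{PSL}_2)$, compatibly with the action of $\vp$. The degree is the weight under conjugation by diagonal matrices.

A \emph{unit} will mean $\pm\kappa^j$, with the sign and $j\in\Z$ independent of $r$. We write $\doteq$ for equality up to a unit. We use two relations from \cite{Le}.

\emph{Exchange.} Exchanging two consecutive heights with states $\epsilon,\epsilon'$ multiplies a diagram by $\kappa^{\pm2\epsilon\epsilon'}$. The sign depends on the order of the two endpoints along $I$. For one of the two assignments with $\epsilon\neq\epsilon'$ there is an additional term, divisible by $\kappa-1$, in which the two states are interchanged.

\emph{Cutting.} A strand may be pulled to $I$ and cut. This gives a combination, with unit coefficients, of the two diagrams whose new endpoints have consecutive heights and opposite states.

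\subsection{Arcs}
An \emph{arc} is a simple arc with both ends on $I$. Let $x_\gamma$ and $\bar x_\gamma$ be the arc $\gamma$ with states $(+,+)$ and $(-,-)$. For an oriented arc, let $y_\gamma$ have state $+$ at its start and $-$ at its end, with the start higher. These elements have degrees $1$, $-1$ and $0$.

\begin{lemma}\label{L:arcs}
Let $\gamma,\delta$ be disjoint arcs.
\begin{enumerate}
\item $x_\gamma x_\delta=\kappa^jx_\delta x_\gamma$ for some $j\in\Z$.
\item If $\gamma,\delta,\beta$ bound a triangle, with $\gamma$ and $\delta$ oriented towards their common corner, then $x_\beta=u\,x_\gamma y_\delta+u'x_\delta y_\gamma$ for units $u,u'$.
\item Modulo products $x_{\gamma'}\bar x_{\delta'}$, we have
\[
y_\gamma y_\delta=\kappa^{\pm4\gamma\cdot\delta}y_\delta y_\gamma,\qquad y_\gamma y_{\gamma^{-1}}\doteq1,
\]
and $y_{\gamma\delta}\doteq y_\gamma y_\delta$ when $\gamma,\delta,\gamma\delta$ bound a triangle. Modulo the same products, the closed curve parallel to $\gamma$ is $z+z^{-1}$ with $z\doteq y_\gamma$.
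\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by exchanging equal states.

For (2), put the outer ends of $\gamma$ and $\delta$ on top with state $+$. Put the two ends at the common corner below them, with states $+$ and then $-$. The two ways of assigning these last heights give $x_\gamma y_\delta$ and $x_\delta y_\gamma$ up to units. They differ by one crossing. In its Kauffman resolution the remaining term is $x_\beta$ times a trivial arc with opposite states, which is a unit.

For (3), the states of $y_\gamma y_\delta$ read $+,-,+,-$ from the top. Exchanging the middle two gives $+,+,-,-$, at the cost of a multiple of $x_\gamma\bar x_\delta$. The same applies to $y_\delta y_\gamma$, and the resulting diagrams differ by exchanges of equal states. The four exchange factors multiply to $\kappa^{\pm4\gamma\cdot\delta}$.

Cutting $y_{\gamma\delta}$ at an intermediate height gives a unit combination of $y_\gamma y_\delta$ and $x_\gamma\bar x_\delta$. Taking $\delta=\gamma^{-1}$, with $\gamma\delta$ a trivial arc, gives $y_\gamma y_{\gamma^{-1}}\doteq1$.

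Finally, cut the closed curve, choosing the heights so that the term with $-$ on top can be exchanged with no additional term. This gives $uy_\gamma+u'y_{\gamma^{-1}}$ for units $u,u'$. The product of these two terms is congruent to a constant which does not depend on $\gamma$. For a trivial arc the terms are $-\kappa^4$ and $-\kappa^{-4}$, so this constant is $1$.
\end{proof}

A \emph{triangulation} is a maximal system of disjoint, non-trivial, pairwise non-isotopic arcs. It contains the arc $\partial$ parallel to $\partial F$. It cuts $F$ into triangles with distinct sides and $n$ once-punctured monogons. Any two triangulations are related by a sequence of flips, each replacing one arc \cite{Ha}.

Fix a triangulation $\Delta$, and a spanning tree of its triangles rooted at $\partial$. Let $\Gamma$ be the set of arcs, other than $\partial$, which the tree does not cross. We order and orient them. They form a basis of $\pi$, which contains the boundaries $\partial_1,\dots,\partial_n$ of the monogons. For $t\in\Z_{\ge0}^\Gamma$ put $x^t=\prod x_\gamma^{t_\gamma}$ and $y^t=\prod y_\gamma^{t_\gamma}$.

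\begin{lemma}\label{L:PBW}
The algebra $\Sk$ is spanned by monomials in $x_\gamma,y_{\gamma^{\pm1}},\bar x_\gamma$, $\gamma\in\Gamma$, in which the $x$'s are on the left and the $\bar x$'s are on the right.
\end{lemma}

\begin{proof}
These elements generate $\Sk$, by cutting. Let $\Sk_{\le j}$ be the span of the products of at most $j$ of them. By exchange, their commutators lie in $(\kappa-1)\Sk_{\le2}$. So the ordered monomials span $\Sk_{\le j}$ modulo $(\kappa-1)\Sk_{\le j}$, and Nakayama's lemma applies.
\end{proof}

\begin{lemma}\label{L:torus}
For each $u\in\Sk$ there is a monomial $x^d$ such that $x^du$ is a finite sum of elements $u_j\in\Sk$, $j\in\Z^\Gamma$, with $u_jx_\gamma=\kappa^{j_\gamma}x_\gamma u_j$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
By \cite{LY}, $\Sk$ embeds in a quantum torus among whose generators are the $x_\gamma$, $\gamma\in\Gamma$. There the operators $\operatorname{Ad}_\gamma(u)=x_\gamma^{-1}ux_\gamma$ commute and are diagonal, with eigenvalues powers of $\kappa$. Let $\Sk'=\bigcup_dx^{-d}\Sk$. Since $\Sk$ is commutative modulo $\kappa-1$, each $\operatorname{Ad}_\gamma-\kappa^i$ maps $\Sk'$ into $(\kappa-1)\Sk'$. For $i\neq j$, the element $(\kappa^j-\kappa^i)/(\kappa-1)$ is invertible in $\cR$. Hence the Lagrange interpolation operators $\prod_{i\ne j}(\operatorname{Ad}_\gamma-\kappa^i)/(\kappa^j-\kappa^i)$ preserve $\Sk'$, and the eigencomponents of $u$ lie in $\Sk'$.
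\end{proof}

\subsection{The action on state spaces}
Fix $\alpha_1,\dots,\alpha_n$ and $\omega$ as in Definition \ref{D:adm}. For $m\in\Z$, let $\alpha_0(m)$ be the solution of \eqref{E:m}, and let $\V_m(\omega)$ be the corresponding state space. Define
\[
\M(\omega)=\bigoplus_mV_{\alpha_0(m)}^*\otimes\V_m(\omega),\qquad
\M=\bigoplus_{\omega'\in\omega+H^1(\Sigma;\Z/2\Z)}\M(\omega').
\]
By semisimplicity, if $p_0$ is colored by any module $X$ with weights congruent to $\alpha_0(0)$ modulo $2$, the state space is naturally $\Hom_\cat(\M(\omega)^*,X)$.

An $S_1$-colored tangle with $2j$ endpoints, together with a vertical $X$-colored strand, maps the state space of $X$ to that of $X\otimes S_1^{\otimes2j}$. It changes $\omega$ by the Poincar\'e dual of its class modulo $2$. This map is natural in $X$, so it defines a morphism $S_1^{\otimes2j}\otimes\M\to\M$. Inserting the states gives an operator on $\M$. This is the usual internal skein algebra construction \cite{BBJ,Hai}. By (T1) it is an action of $\Sk$, with $\kappa=q^{\pm1/4}$.

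We name the states so that degree one raises weights by $2$. This is harmless, since exchanging their names amounts to reflecting $F$, inverting $\kappa$ and rescaling. Each argument below involves finitely many coefficients in $\cR$, and these can be evaluated at $\kappa=q^{\pm1/4}$ for large $r$. \emph{From now on $r$ is assumed large.}

The map $\vp$ acts on $\M$ by an operator $\Phi$ with $\Phi u=\vp(u)\Phi$. Even elements of $\Sk$ preserve $\M(\omega)$. Let $\M_m$ be the weight space of weight $-\alpha_0(0)-(r-1)+2m$. It vanishes for $m<0$. For $0\le m<r$ we have $\M_m(\omega)\cong\bigoplus_{j\le m}\V_j(\omega)$. Hence
\begin{equation}\label{E:Z}
\dim\M_m(\omega)=r^g\binom{m+N-1}{m},\qquad
\tr(\vp\,|\,\V_m(\omega))=Z_m-Z_{m-1},
\end{equation}
where $Z_m=\tr(\Phi\,|\,\M_m(\omega))$.

The stated versions of $\partial$ act by matrix entries of the double braiding of $S_1$ with $\M$, or of its inverse. The $R$-matrix is triangular, so for one orientation of $\partial$ we have
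\begin{equation}\label{E:K}
y_\partial\doteq K^{\pm1}\quad\text{on }\M,
\end{equation}
where $K$ acts on a vector of weight $\beta$ by $q^\beta$.

\section{A monomial model for the mapping class group action}

\subsection{A basis}
Put $W=\M_0(\omega)$, a space of dimension $r^g$.

\begin{prop}\label{P:basis}
For $0\le m<r$ we have $\M_m=\bigoplus_{|t|=m}x^t\M_0$, and each $x^t$ is injective on $\M_0$. Orient the $\partial_i$ in the same sense, suitably chosen. Then $y_{\partial_i}\doteq q^{\alpha_i}$ on $\M_0$.
\end{prop}

\begin{proof}
Let $C_m=\M_m/\sum_{\gamma\in\Gamma}x_\gamma\M_{m-1}$. By Lemma \ref{L:PBW}, elements of positive degree lie in $\sum x_\gamma\Sk$. So the $y_\gamma$ act on $C_m$, and they satisfy the relations of Lemma \ref{L:arcs}(3) exactly. Induction along the tree shows that $y_\partial^{\pm1}\doteq\prod_iy_{\partial_i}$ on $C_m$.

The operators $y_{\partial_i}$ commute on $C_m$. The closed curve around $p_i$ acts by $q^{\alpha_i}+q^{-\alpha_i}$. So on a common eigenvector, $y_{\partial_i}\doteq q^{\epsilon_i\alpha_i}$ for some signs $\epsilon_i$. Comparing with \eqref{E:K} gives
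\[
q^{\epsilon(\alpha_1+\dots+\alpha_n+2m)}=u\prod_{i=1}^nq^{\epsilon_i\alpha_i},
\]
where the sign $\epsilon$ and the unit $u$ do not depend on $m$. Subset sums of the $\alpha_i$ are irrational, so all $\epsilon_i$ equal $\epsilon$, and $q^{2\epsilon m}=u$. Since $C_0=\M_0\neq0$, we get $u=1$. This proves the last claim, and shows that $C_m=0$ for $0<m<r$.

Thus the spaces $x^t\M_0$ span $\M_m$. The dimension count \eqref{E:Z} finishes the proof.
\end{proof}

We identify $\M_m(\omega)$ with $\Sym^m(\C^\Gamma)\otimes W$ through the vectors
\[
[t,\Omega]=x^ty^t\Omega,\qquad|t|=m,\quad\Omega\in W.
\]

\subsection{The lowest weight space}
The $\bar x_\gamma$ vanish on $\M_0$, so Lemma \ref{L:arcs}(3) holds there exactly. By induction on flips, $y_\gamma$ acts on $\M_0$ as a unit times the monomial in the $y_\delta$, $\delta\in\Gamma$, given by its homology class.

Multiplying the monomials $y^{2h}$ by suitable powers of $\kappa$ gives operators $T(h)$ on $W$, for $h\in H$, such that
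\[
T(h)T(h')=q^{2h\cdot h'}T(h+h'),\qquad T(\partial_i)=q^{2\alpha_i}.
\]
Here we have fixed the sign of the intersection form. Let $H_0\subset H$ be the span of the $\partial_i$, so that $H/H_0=H_1(\Sigma)$. The operator $U=\Phi|_W$ satisfies
\[
UT(h)U^{-1}=q^{\ell(h)}T(\vp_*h),
\]
where $\ell\colon H\to\frac14\Z$ is linear and independent of $r$. It vanishes on $H_0$, because the colors are invariant.

\begin{prop}\label{P:gauss}
Suppose $D=|\det(1-\vp_*)|$ is odd. Then $U$ and the $T(h)$ are unitary for some inner product on $W$. There is a rational polynomial $Q_0$ of degree at most two, independent of $r$, such that
\[
\tr(T(h)U)=q^{Q_0(h)}\sum_\chi c_\chi\,\chi(h),\qquad|c_\chi|=D^{-1/2}.
\]
The sum is over the $D$ unitary $\vp$-invariant characters of $H$ with $\chi(\partial_i)=q^{2\alpha_i}$.
\end{prop}

\begin{proof}
The number $q^4$ is a primitive $r$-th root of unity and $\dim W=r^g$. So $W$ is an irreducible module for the $T(h)$, and each $T(rh)$ is a scalar. The character $h\mapsto|T(rh)|$ is trivial on the finite index subgroup $H_0+(1-\vp_*)H$, hence trivial. So the $T(h)$ are unitary for some inner product. By Schur's lemma $U$ is a multiple of a unitary operator, and $|\det U|=1$ by (T3). Thus $U$ is unitary.

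Put $G(h)=\tr(T(h)U)$ and $C=(1+\vp_*)(1-\vp_*)^{-1}$ on $H_1(\Sigma;\Q)$. The bilinear form $h\cdot Ch'$ is symmetric. Conjugating $T(h)U$ by $T(h')$ gives
\[
G(h+d)=q^{\ell(h')+2h\cdot Cd+d\cdot Cd}\,G(h),\qquad d=(1-\vp_*)h'.
\]
Let $Q_0(h)=h\cdot Ch+\ell((1-\vp_*)^{-1}h)$. Then $G_0=q^{-Q_0}G$ is invariant under $(1-\vp_*)H$, and $G_0(h+\partial_i)=q^{2\alpha_i}G_0(h)$. Hence $G_0=\sum c_\chi\chi$ over the stated characters.

The $T(h)$, with $h$ taken modulo $rH+H_0$, form an orthogonal basis of $\operatorname{End}(W)$. So the mean value of $|G|^2$ is $1$, and $\sum|c_\chi|^2=1$.

Finally, $G(h+rh')=T(rh')G(h)$. Therefore $G_0(h+rh')$ is a constant of modulus one times $\psi_{h'}(h)G_0(h)$, where
\[
\psi_{h'}(h)=e^{-2\pi i\,h\cdot Ch'}=e^{-4\pi i\,h\cdot(1-\vp_*)^{-1}h'}.
\]
It follows that $|c_{\chi\psi_{h'}}|=|c_\chi|$. The $\psi_{h'}$ are the squares of the characters of $H_1(\Sigma)/(1-\vp_*)H_1(\Sigma)$. This group has odd order, so all the $|c_\chi|$ are equal.
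\end{proof}

\subsection{The matrix of a mapping class}
Let $E_0,\dots,E_l$ be coordinate spaces with $E_l=E_0$, and let $B_j\colon E_{j-1}\to E_j$ be matrices. For a sequence $\bt=(t_0,\dots,t_l)$ of exponents of degree $m$, put
\begin{equation}\label{E:a}
a(\bt)=\prod_{j=1}^l\langle t_j|\Sym^mB_j|t_{j-1}\rangle,
\end{equation}
where matrix entries are taken in the monomial bases.

\begin{prop}\label{P:matrix}
There are integer matrices $B_j$ with $E_0=\C^\Gamma$, and a linear map $\bt\mapsto h(\bt)\in H$, all independent of $r$, such that for $m/r$ small
\[
\Phi[t_0,\Omega]=\sum_{t_1,\dots,t_l}a(\bt)\,w_0(\bt)\,[t_l,T(h(\bt))U\Omega].
\]
They have the following properties.
\begin{enumerate}
\item The weight $w_0$ extends holomorphically to a polydisc of radius proportional to $r$. The functions $r^{-1}\log w_0(r\nu)$ converge uniformly near $\nu=0$ to a function vanishing to second order at $0$.
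\item For a character $\chi$ of $H$, we have $\sum_\bt a(\bt)\chi(h(\bt))|t_l\rangle\langle t_0|=\Sym^mB(\chi)$. Here $B(\chi)$ is the Fox Jacobian of $\vp^{\pm1}$ at $\chi^{\pm1}$, up to transposition and rescaling of the bases by values of $\pm\chi$.
\end{enumerate}
The same holds for the powers of $\vp$.
\end{prop}

\begin{proof}
Suppose $\gamma,\delta,\beta$ bound a triangle, and let $\Omega\in\M_0$. To expand $x_\beta^j\Omega$, apply Lemma \ref{L:arcs}(2) to the rightmost factor. Move the resulting $x_\gamma$ or $x_\delta$ to the left, past the remaining powers of $x_\beta$, and repeat. This gives a sum over words of length $j$ in two letters.

Reorder a word with $i$ letters $\gamma$ to $x_\gamma^ix_\delta^{j-i}y_\delta^iy_\gamma^{j-i}\Omega$. Its coefficient is a sign $(\pm1)^i(\pm1)^{j-i}$, times $\kappa$ to a quadratic polynomial in $(i,j)$, times $\kappa^{e}$ to the number of inversions of the word. Here $e\in\Z$ is fixed. Summing over words gives a Gaussian binomial coefficient. Up to another quadratic power of $\kappa$, it equals
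\[
\binom ji\frac{p(j)}{p(i)\,p(j-i)},\qquad p(j)=\prod_{i'=1}^j\frac{\sin i'\vartheta}{i'\vartheta},\qquad\vartheta=\frac{e\pi}{8r}.
\]
By Lemma \ref{L:arcs}(1), this eliminates the side $\beta$ from any monomial in the arcs of a triangulation, at the cost of a further quadratic power of $\kappa$.

Now $\Phi[t_0,\Omega]=\vp(x^{t_0})\vp(y^{t_0})U\Omega$ is a monomial in the arcs of $\vp\Delta$. Join $\vp\Delta$ to $\Delta$ by flips, and eliminate each arc just before it is flipped. Then eliminate the arcs of $\Delta\setminus\Gamma$, following the tree away from its root. Let $t_j$ record the exponents after the $j$-th step. The ordinary binomial coefficients and the signs make up \eqref{E:a}. The classes of the three sides of a triangle add up to zero modulo $2$, so the leftover $y$'s combine to $y^{t_l}T(h(\bt))$. This proves the formula, with $w_0$ the product of a quadratic power of $\kappa$ and of factors $p^{\pm1}$ evaluated at linear forms in $\bt$.

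For (1) we may assume $e\neq0$. Put $X=\pi/|\vartheta|$. The product formula for the sine gives
\[
p(j)=\prod_{b\ge1}\frac{\Gamma(bX+j+1)}{\Gamma(bX-j)\,(bX)^{2j+1}},
\]
where $\Gamma(\cdot)$ is Euler's function. The right side is holomorphic for $|j|<X/3$. By Stirling's formula, its logarithm is
\[
\int_0^{j+1/2}\log\frac{\sin z\vartheta}{z\vartheta}\,dz+O\big((|j|+1)\vartheta^2\big).
\]
This gives (1).

For (2), perform the same computation at $\kappa=1$ with $m=1$. It is then an identity between functions on upper triangular representations. There the $y_\gamma^2$ are the values of the diagonal character. The $x_\gamma y_\gamma$ are, up to signs and values of that character, the coordinates of the cocycle in the upper right corner.
\end{proof}

We also need the matrices of elements of $\Sk$. Regard $\Sym^m(\C^\Gamma)$ as a space of polynomials in variables $z_\gamma$. For multi-indices with $|p|=|p'|$, put $O_{p,p'}=m^{-|p|}z^p\partial_z^{p'}$. A function $b(t/m)$ acts diagonally on monomials $z^t$.

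\begin{prop}\label{P:ops}
Let $u\in\Sk$ be even of degree zero. For $m\le r/2$, it acts on $\M_m(\omega)$ as a finite sum
\[
u=\sum O_{p,p'}\,b_{p,p',h}(t/m)\otimes T(h),
\]
with index set independent of $r$ and $m$, and with entire functions $b_{p,p',h}$. Suppose $r\to\infty$, $m/r\to s>0$, and $2\pi\alpha_i/r\to\theta_i$. Then each $b_{p,p',h}(\nu)$ converges locally uniformly, to a function which extends to an entire function of $(s,\nu)$. At $s=0$ only the terms with $p=p'=0$ remain, and they give the restriction of $u$ to diagonal representations.
\end{prop}

\begin{proof}
Write $x^du=\sum u_j$ as in Lemma \ref{L:torus}. For $\Omega\in\M_0$,
\[
x^du\,x^t\Omega=\sum_j\kappa^{j\cdot t}x^tu_j\Omega .
\]
By Lemma \ref{L:PBW}, $u_j\Omega$ is a fixed combination of vectors $x^{t'}y^h\Omega$. Cancel $x^d$ using Proposition \ref{P:basis}. Since $u$ is even, this gives
\[
u[t,\Omega]=\sum_{j,h}f_{j,h}(\kappa^t)\,[t+j,T(h)\Omega].
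\]
Here $h$ ranges over a finite subset of a complement of $H_0$. The $f_{j,h}$ are fixed Laurent polynomials in the $\kappa^{t_\gamma}$, with coefficients in $\cR[q^{\pm2\alpha_i}]$.

These $T(h)$ are linearly independent. So $f_{j,h}(\kappa^t)$ vanishes whenever $t\ge0$, $|t|\le r/2$, and $t+j$ has a negative entry. Its degree is bounded, so it vanishes identically on each hyperplane $t_\gamma=i$ with $0\le i<-j_\gamma$. Write $j=p-p'$ with $p,p'\geq0$ of disjoint support. Dividing $f_{j,h}$ by the linear factors $(t_\gamma-i)/m$ defines the entire function $b_{p,p',h}$.

Since $\kappa^{t_\gamma}\to e^{\pm\pi is\nu_\gamma/4}$ for $t=m\nu$, the convergence follows. At $s=0$ we are evaluating the $f_{j,h}$ at $\kappa=\kappa^{t_\gamma}=1$. This computes $u$ in the commutative algebra modulo the $\bar x_\gamma$, where a degree zero element involves only the $y_\gamma$.
\end{proof}

\section{Deformed symmetric powers}

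In this section the $B_j$ are arbitrary complex matrices, ranging over a compact set. Let $d=\sum_{j=0}^l\dim E_j$. For $A=(A_0,\dots,A_l)\in\C^d$, viewed as a list of diagonal matrices, put
\[
B[A]=e^{A_l}B_l\cdots e^{A_1}B_1e^{A_0}.
\]
For functions $f$ and $b$ on a polydisc in $\C^d$, define
\[
\cK[f,b]=\sum_\bt a(\bt)\,e^{mf(\bt/m)}\,b(\bt/m)\,|t_l\rangle\langle t_0| .
\]
If $f(\nu)=A\cdot\nu$ and $b=1$, this is $\Sym^mB[A]$. The entries $a(\bt)$ may have any sign, so there can be exponential cancellation in this sum.

\begin{lemma}\label{L:asym}
In each of the following statements, $f$ and $b$ are holomorphic on the polydisc of radius $R$, with $|f|\le\ve$ and $|b|\le1$.
\begin{enumerate}
\item Fix a Hermitian norm on $E_0$ and $\eta>0$. There are $R,\ve,C>0$ such that
\[
\|\cK[f,b]\|\le Cm^d(\|B[0]\|+\eta)^m.
\]
\item Suppose $B[0]$ has a simple eigenvalue of strictly largest modulus. Let $e^{\Lambda(A)}$ be its continuation to $B[A]$. There are $R,\ve,C>0$ with the following properties. The equations
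\[
A^*=\nabla f(\nu^*),\qquad\nu^*=\nabla\Lambda(A^*)
\]
have a unique solution near $(0,\nabla\Lambda(0))$. Put $S=f(\nu^*)+\Lambda(A^*)-A^*\cdot\nu^*$, and let $(v_\gamma v'_\delta)$ be the matrix of the dominant eigenprojector of $B[A^*]$. Then, uniformly as $m\to\infty$,
\[
\tr\big(\cK[f,b]\,O_{p,p'}\big)=e^{mS}\big(c\,b(\nu^*)\,v'^{\,p}v^{p'}+o(1)\big),
\qquad\spr\cK[f,1]\le Cm^d|e^{mS}|.
\]
Here $c$ is bounded away from zero, and depends continuously on $f$ and the $B_j$ only.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be holomorphic near the disc $|\zeta|\le R'$, and let $|z|<R'$ and $\tau>0$. The Cauchy--Pompeiu formula gives
\[
F(z)=\frac{m\tau}\pi\int_{|\zeta|<R'}F(\zeta)e^{m\tau(z-\zeta)\bar\zeta}\,d^2\zeta
+\frac1{2\pi i}\oint_{|\zeta|=R'}F(\zeta)e^{m\tau(z-\zeta)\bar\zeta}\frac{d\zeta}{\zeta-z}.
\]
The exponential is at most $e^{m\tau|z|^2/4}$ in the disc, and at most $e^{-m\tau R'(R'-|z|)}$ on the circle.

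In case (1), put $A^*=\nu^*=0$. In case (2), the solution exists by the implicit function theorem, and $A^*=O(\ve)$. Apply the formula in each variable to the function $b(\nu)e^{m(f(\nu)-A^*\cdot\nu)}$, where $\nu=\nu^*+\zeta$, at the point $z=\bt/m-\nu^*$. Multiply by $a(\bt)e^{A^*\cdot\bt}|t_l\rangle\langle t_0|$ and sum over $\bt$. We obtain
\begin{equation}\label{E:int}
\cK[f,b]=\Big(\frac{m\tau}\pi\Big)^d\int_{|\zeta_i|<R'}b(\nu^*+\zeta)\,
e^{m\left(f(\nu^*+\zeta)-(A^*+\tau\bar\zeta)\cdot(\nu^*+\zeta)\right)}
\Sym^mB[A^*+\tau\bar\zeta]\;d^{2d}\zeta+\mathcal E .
\end{equation}
The points $z$ are bounded, and $\sum|a(\bt)|$ grows at most exponentially. So, if $\tau\le1$, $R'$ is large and $\ve R'$ is small, then
\[
\|\mathcal E\|=O\big(m^dC_1^me^{-m\tau R'^2/2}\big),
\]
with $C_1$ independent of $\tau$ and $R'$. We choose $\tau$ first. Then we choose $R'$ so large that $\mathcal E$ is negligible, then $R=2(R'+|\nu^*|+1)$, and finally $\ve$.

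For (1), we have $\|B[A]\|\le(\|B[0]\|+\eta/2)e^{C_2|A|}$ for all $A$. The integrand therefore has norm at most
\[
(\|B[0]\|+\eta/2)^m\,e^{m(\ve+C_2\tau|\zeta|-\tau|\zeta|^2)} .
\]
Since $C_2\tau|\zeta|-\tau|\zeta|^2\le C_2^2\tau/4$, the claim follows for small $\tau$ and $\ve$.

For (2), choose a Hermitian norm adapted to $B[A^*]$. This means that the dominant eigenline is orthogonal to the invariant complement, and that $B[A^*]$ has strictly smaller norm on the complement. The largest singular value is then simple, and its singular vectors span the eigenline. First order perturbation theory gives
\[
\log\|B[A^*+A]\|\le\re\big(\Lambda(A^*)+\nu^*\cdot A\big)+C_3|A|^2
\]
for small $A$. The left side grows at most linearly, so this holds for all $A$ after increasing $C_3$.

By Cauchy's estimates, $f(\nu^*+\zeta)-f(\nu^*)-A^*\cdot\zeta=O(\ve|\zeta|^2)$. Taking $\tau$ and then $\ve$ small, the integrand of \eqref{E:int} has norm at most
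\[
|e^{mS}|\,e^{-m\tau|\zeta|^2/2}.
\]
This bounds the spectral radius. It also shows that only a small neighborhood of $\zeta=0$ contributes to the trace.

In that neighborhood we use Wick's formula. The series $\sum_mZ^m\tr(\Sym^m(B)\,z^p\partial_z^{p'})$ equals $\det(1-ZB)^{-1}$ times the permanent of the submatrix of $ZB(1-ZB)^{-1}$ with rows $p'$ and columns $p$. Its pole nearest to the origin gives
\[
\tr\big(\Sym^m(B[A])\,O_{p,p'}\big)=e^{m\Lambda(A)}\big(c_0(A)\,v'(A)^pv(A)^{p'}+O(1/m)\big).
\]
Here $c_0=\prod(1-\mu e^{-\Lambda})^{-1}\neq0$, the product being over the other eigenvalues $\mu$.

The trace is now a Laplace integral. Its phase is critical at $\zeta=0$ with value $S$, and its real part is at most $\re S-\tau|\zeta|^2/2$. Rescale $\zeta$ by $\sqrt m$ and use dominated convergence. The limiting Gaussian integral is non-zero, because its quadratic form has negative definite real part.
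\end{proof}

\section{Implications for pseudo-Anosov maps}

In this section we assume that $\det(1-\vp_*)$ is odd, and we prove the two theorems of the introduction.

\subsection{The growth of traces}
Let $\chi_0\colon H\to\{\pm1\}$ be the orientation character of the invariant foliations. It is $\vp$-invariant, and $\chi_0(\partial_i)=(-1)^{k_i}$.

\begin{lemma}\label{L:PF}
Let $\chi$ be a $\vp$-invariant character of $H$ with $\chi(\partial_i)=(-1)^{k_i}$. If $\chi\ne\chi_0$, then $\spr B(\chi)<\lambda$. The matrix $B(\chi_0)$ has a simple eigenvalue $\pm\lambda$, and its other eigenvalues have smaller modulus.
\end{lemma}

\begin{proof}
By Proposition \ref{P:matrix}(2), apart from eigenvalues equal to $1$, the eigenvalues of $B(\chi)$ are those of $\vp^{\pm1}$ on $H^1(\pi;\C_{\chi^{\pm1}})$. The character $\chi$ has finite order. Consider the branched cover of $\Sigma$ defined by $\ker\chi\cap\ker\chi_0$. The map $\vp$ lifts to it, and the lifted foliations are orientable.

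On the first cohomology of this cover, the lift has a simple eigenvalue $\pm\lambda$ of strictly largest modulus \cite[Theorem 5.3]{Mc}. Its eigenvector is the $1$-form defining a foliation, and so lies in the $\chi_0$-isotypic component. Removing the marked points only adds eigenvalues of modulus one. The twisted cohomology groups are the isotypic components of the punctured cover, which proves the lemma.
\end{proof}

Fix an admissible $\theta$ close to $\theta^\Sol$ and a sequence of decorations converging to it. We keep $\alpha_1,\dots,\alpha_n$ and allow $m$ to vary, with $m/r\to s\in(0,s_0]$ for a small $s_0$. Then $2\pi\alpha_0(m)/r$ tends to
\[
\theta_0(s)=\theta_0+\area(\theta)-4\pi s .
\]
The value $s=\area(\theta)/4\pi$ corresponds to $\theta$ itself. All constants below are uniform for $\theta$ near $\theta^\Sol$.

Put $w(\bt)=w_0(\bt)q^{Q_0(h(\bt))}$ and $f(\nu)=m^{-1}\log w(m\nu)$. Propositions \ref{P:gauss} and \ref{P:matrix} give
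\begin{equation}\label{E:sum}
Z_m=\sum_\chi c_\chi\tr\cK_\chi[f,1].
\end{equation}
Here $\cK_\chi$ is formed after absorbing the factor $\chi(h(\bt))$ into the $B_j$, so that $B[0]=B(\chi)$.

By Proposition \ref{P:matrix}(1), $f$ converges to $f_s(\nu)=s^{-1}\mathcal F(s\nu)$, where $\mathcal F$ is holomorphic and vanishes to second order at $0$. So $f_s$ is analytic in $s$ and $f_0=0$. For small $s_0$, Lemma \ref{L:asym} therefore applies to each of the $D$ terms.

Exactly one of the characters in \eqref{E:sum} is close to $\chi_0$. Call its limit $\chi_\theta$. By Lemma \ref{L:PF}, part (2) of Lemma \ref{L:asym} applies to this term. By part (1), with suitable norms, the other terms are exponentially smaller. Let $(A^*_s,\nu^*_s)$ be the critical point for $f_s$ and $\chi_\theta$, and put
\[
L(s)=e^{\Lambda(A^*_s)} .
\]
This is an analytic function on $[0,s_0]$. It tends to $\pm\lambda$ as $(\theta,s)\to(\theta^\Sol,0)$, so we may assume $|L|>1$.

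\begin{prop}\label{P:growth}
As $r\to\infty$ with $m/r\to s$, we have $Z_{m+1}/Z_m\to L(s)$ and
\[
\frac1r\log|\tr(\vp\,|\,\V_m(\omega))|\longrightarrow\int_0^s\log|L(s')|\,ds' .
\]
If $g=0$, the spectral radius has the same growth rate.
\end{prop}

\begin{proof}
We have $Z_m=c_\chi e^{mS}(c+o(1))$, where $\chi$ is the dominant character and $|c_\chi|=D^{-1/2}$. The exponent $mS$ is the critical value of
\[
(\bt,A)\longmapsto\log w(\bt)+m\Lambda(A)-A\cdot\bt .
\]
Its derivative with respect to the real parameter $m$ is therefore $\Lambda(A^*)$. This gives the limit of the ratio.

In the same way, $mS/r$ tends to the critical value of $\mathcal F(\nu)+s\Lambda(A)-A\cdot\nu$. This value vanishes at $s=0$ and has derivative $\Lambda(A^*_s)$. So $r^{-1}\log|Z_m|$ tends to the stated integral. By \eqref{E:Z}, the trace on $\V_m(\omega)$ is $Z_m(1-L(s)^{-1}+o(1))$, which has the same growth rate.

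The dimensions grow polynomially in $r$, so the growth rate of the spectral radius is at least that of the trace. If $g=0$, then $W$ is a line, and $\Phi$ on $\M_m(\omega)$ is a single operator $\cK_\chi[f,1]$ times a scalar of modulus one. Lemma \ref{L:asym}(2) gives the opposite inequality.
\end{proof}

\subsection{The limiting representation}
Let $\Sk^{\mathrm{ev}}_0$ be the algebra of even elements of degree zero.

\begin{prop}\label{P:char}
For $u\in\Sk^{\mathrm{ev}}_0$, the limit
\[
\sigma_s(u)=\lim\,Z_m^{-1}\tr\big(\Phi u\,|\,\M_m(\omega)\big)
\]
exists and extends analytically to $s\in[0,s_0]$. The map $\sigma_s$ is an algebra homomorphism which kills $\kappa-1$. For $s=0$ it is evaluation at the diagonal representation with character $\chi_\theta$. If $u$ and $u'$ are even of degrees $j\ge0$ and $-j$, then
\begin{equation}\label{E:cyc}
\sigma_s\big(\vp^{-1}(u')\,u\big)=L(s)^j\,\sigma_s(uu').
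\end{equation}
\end{prop}

\begin{proof}
Consider an operator $O_{p,p'}b(t/m)\otimes T(h')$ as in Proposition \ref{P:ops}. Inserting $T(h')$ replaces $\tr(T(h)U)$ by $q^{\ell(h')+2h\cdot\vp_*h'}\tr(T(h+\vp_*h')U)$. By Proposition \ref{P:gauss}, this multiplies the summand of $\chi$ by
\[
\chi(h')\exp\big(s\,\beta(h',\bt/m)+o(1)\big),
\]
where $\beta$ is a fixed bilinear form. By Lemma \ref{L:asym}, the normalized trace of our operator converges to
\[
v'^{\,p}\,v^{p'}\;b(\nu^*_s)\;\chi_\theta(h')\,e^{s\beta(h',\nu^*_s)},
\]
where $b$ denotes the limiting function, evaluated at the last block of coordinates.

This expression is analytic in $s$, and it is multiplicative in the data $(p,p',b,h')$. When a product of two such operators is put back in normal form, the correction terms have coefficients tending to zero. Hence $\sigma_s$ is multiplicative. It kills $\kappa-1$ because $\kappa\to1$. The description of $\sigma_0$ is the last statement of Proposition \ref{P:ops}.

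Finally, cyclicity of the trace gives
\[
\tr\big(\Phi uu'\,|\,\M_{m+j}(\omega)\big)=\tr\big(\Phi\,\vp^{-1}(u')\,u\,|\,\M_m(\omega)\big).
\]
Divide by $Z_m$ and use Proposition \ref{P:growth} to obtain \eqref{E:cyc}.
\end{proof}

Write $\pi_1(Y)=\pi\rtimes\Z$, where the stable letter is the orbit of a point of $I$.

\begin{prop}\label{P:rep}
There are representations $\rho_s\colon\pi_1(Y)\to\PSL$, for $s\in[0,s_0]$, with the following properties.
\begin{enumerate}
\item The stable letter is sent to $\diag(L(s)^{1/2},L(s)^{-1/2})^{\pm1}$.
\item The loop $\partial$ is sent to a diagonal rotation by $\theta_0(s)$, and $\partial_i$ to a rotation by $\theta_i$.
\item For finitely many $s$, including $s=0$, the representation $\rho_s$ is diagonal. For the other $s$ it is irreducible, and locally analytic in $s$ up to conjugation. Up to conjugation the family is continuous everywhere.
\end{enumerate}
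\end{prop}

\begin{proof}
For $\gamma\in\Gamma$, let $(\gamma_{ij})$ be the matrix entries of the holonomy. Consider the even functions
\[
u_\gamma=\gamma_{11}\gamma_{12},\qquad u'_\gamma=\gamma_{11}\gamma_{21},
\]
of degrees $1$ and $-1$. For small $s_0$ we have $\sigma_s(\gamma_{11}^2)\ne0$, by continuity from $s=0$. On the locus where the $\gamma_{11}$ are non-zero, the functions $\gamma_{11}^2,u_\gamma,u'_\gamma$ are coordinates on $\Hom(\pi,\PSL)$.

The matrix $\big(\sigma_s(u_\gamma u'_\delta)\big)$ has rank at most one. Factor it as a product of two vectors of equal norm, and take these as the values of the $u_\gamma$ and $u'_\delta$. This defines $\rho_s$ on $\pi$, up to diagonal conjugation, so that $\sigma_s$ is evaluation at $\rho_s$. It is locally analytic in $s$ where the matrix is non-zero. It is diagonal, and the family is continuous, where the matrix vanishes.

Taking $j=0$ in \eqref{E:cyc} shows that $\sigma_s$ is $\vp$-invariant. If $\rho_s$ is not diagonal, some $u_\gamma$ and some $u'_\delta$ are non-zero at $\rho_s$. Apply \eqref{E:cyc} with powers of these functions. It shows that $\vp$ multiplies the value at $\rho_s$ of every even function of degree $j$ by $L(s)^j$. In both cases $\rho_s$ extends to $\pi_1(Y)$ as in (1).

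The loop $\partial$ commutes with the stable letter and $|L|\neq1$, so its image is diagonal. Its eigenvalues are given by \eqref{E:K}. The square of the closed curve around $p_i$ acts by $(q^{\alpha_i}+q^{-\alpha_i})^2$, which tends to $4\cos^2(\theta_i/2)$. This proves (2).

If $\rho_s$ is diagonal, then $e^{i\theta_0(s)}=\prod_{i\ge1}e^{\pm i\theta_i}$ for some signs. This happens for only finitely many $s$. Otherwise $\rho_s$ moves both fixed points of the stable letter, so it is irreducible.
\end{proof}

The next lemma is not needed for the asymptotics. It shows that the branch $\rho_s$ can be described without reference to the TQFT; compare \cite{HPS}.

\begin{lemma}\label{L:unique}
Consider the irreducible characters of $\pi_1(Y)$ near that of $\rho_0$ which have the same squared traces as $\rho_0$ on $\partial_1,\dots,\partial_n$. They lie on a single smooth germ of a complex curve.
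\end{lemma}

\begin{proof}
Conjugate so that the stable letter is diagonal, with eigenvalue ratio $L$ near $L(0)$, and so that the $u_\gamma$ and $u'_\gamma$ are small. At $\rho_0$, the linearization of the defining equations is block diagonal in the variables $\gamma_{11}^2$, $u_\gamma$ and $u'_\gamma$.

The first block is injective, because $\det(1-\vp_*)\ne0$ and $\theta_i\notin\pi\Z$. The second block has a one-dimensional kernel, because $L(0)$ is a simple eigenvalue. So does the third, by Poincar\'e duality.

Apply the implicit function theorem, equivariantly for diagonal conjugation. The solutions lie on a smooth threefold with coordinates $(z,z',L)$, where $z$ and $z'$ have degrees $1$ and $-1$. They satisfy one further equation of the form $z\,G(zz',L)=0$, and $\partial G/\partial L\ne0$ since the eigenvalue is simple. Irreducibility forces $zz'\ne0$. So the characters lie on the smooth curve $G=0$.
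\end{proof}

\subsection{Volume and stretch factor}
We recall the volume of a representation $\rho\colon\pi_1(Y)\to\PSL$ from \cite{Du,Fr}. Choose a fixed point at infinity for each peripheral subgroup. Then $\Vol(\rho)$ is the total signed volume of the straightened simplices of an equivariant map to $\mathbb H^3$ which sends the cusps to these points. It does not depend on the choices. It vanishes for diagonal representations.

One may use simplices with at most one ideal vertex. So the volume is continuous along continuous paths with continuous fixed points. Along a smooth path whose meridians are rotations by angles $\theta_j$, Hodgson's form of Schl\"afli's formula \cite{Ho,CCGLS,Du} reads
\begin{equation}\label{E:schlafli}
d\Vol=-\tfrac12\sum_j\ell_j\,d\theta_j .
\end{equation}
Here the sum is over cusps, and $\ell_j$ is the signed translation length of a suitably oriented longitude.

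\begin{theo}\label{T:vol}
There is a neighborhood of $\theta^\Sol$ with the following property. Let $\theta$ be an admissible vector in it, and let $\rho_\theta$ be the representation of Proposition \ref{P:rep} at $s=\area(\theta)/4\pi$. Then $\rho_\theta$ sends the loop around $p_i$ to a rotation by $\theta_i$, and for every sequence of decorations converging to $\theta$,
\[
\lim_{r\to\infty}\frac{2\pi}r\log|\tr\V_r(\vp)|=|\Vol(\rho_\theta)|>0 .
\]
If $g=0$, the same holds for $\spr\V_r(\vp)$. As $\theta\to\theta^\Sol$, the character of $\rho_\theta$ tends to that of the affine holonomy of the Sol structure.
\end{theo}

\begin{proof}
Follow the path $\rho_s$. At the cusp of $p_0$ use the fixed point $\infty$. At the other cusps the meridians are rotations by constant angles outside $\pi\Z$. Their fixed points therefore vary continuously, and are fixed by the whole peripheral subgroups.

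Only $\theta_0(s)$ varies along the path, and $d\theta_0=-4\pi\,ds$. The stable letter is a longitude at $p_0$, with translation length $\log|L(s)|$. Away from finitely many values of $s$, formula \eqref{E:schlafli} gives
\[
\frac{d}{ds}\Vol(\rho_s)=\pm2\pi\log|L(s)| .
\]
The sign is constant, since the sense of the rotation at $\infty$ is fixed by \eqref{E:K}. The volume is continuous and vanishes at $s=0$. Hence
\begin{equation}\label{E:vol}
|\Vol(\rho_s)|=2\pi\int_0^s\log|L(s')|\,ds'>0 .
\end{equation}
Comparing with Proposition \ref{P:growth} gives the stated limits.

As $\theta\to\theta^\Sol$, the representation $\rho_\theta$ tends to the diagonal representation given by $\chi_0$ and $\pm\lambda$. This is the linear part of the affine action of $\pi_1(Y)$ transverse to one of the invariant foliations.
\end{proof}

\begin{theo}\label{T:stretch}
For each $\eta>0$ there is a neighborhood of $\theta^\Sol$ with the following property. For every admissible $\theta$ in it, and every sequence of decorations converging to $\theta$,
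\[
\left|\frac{4\pi}{r\area(\theta)}\log\spr\V_r(\vp)-\log\lambda\right|<\eta
\]
for all large $r$.
\end{theo}

\begin{proof}
The lower bound follows from Theorem \ref{T:vol} and \eqref{E:vol}, since $|L|\to\lambda$ and the dimensions grow polynomially.

For the upper bound, note that $\vp^{\pm j}(\gamma)$ has word length $e^{j(\log\lambda+o(1))}$ at most \cite{FLP}. Choose $j$ such that the Fox matrices $B(\chi)$ of $\vp^j$ have norm at most $e^{j(\log\lambda+\eta/3)}$, for all unitary characters $\chi$ of $H$.

By Proposition \ref{P:matrix} applied to $\vp^j$, we can write $\Phi^j=\sum_h\cK_h\otimes T(h)U^j$ on $\M_m(\omega)$, with polynomially many terms. The operators $T(h)U^j$ are unitary. The operator $\cK_h$ is a Fourier coefficient of the function $\chi\mapsto\cK_\chi[f,1]$ on the torus of unitary characters, where now $f(\nu)=m^{-1}\log w_0(m\nu)$. For small $m/r$, Lemma \ref{L:asym}(1) therefore bounds $\|\Phi^j\|$ by a polynomial in $m$ times $e^{mj(\log\lambda+\eta/2)}$. Since $\V_m(\omega)$ is a summand of $\M_m(\omega)$ and $m/r\to\area(\theta)/4\pi$, the theorem follows.
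\end{proof}

\begin{rem}
In particular, $\V_r(\vp)$ has infinite order for all large $r$, and it preserves no positive definite inner product.
\end{rem}

\begin{rem}
Oddness of $\det(1-\vp_*)$, as opposed to its non-vanishing, was used only in the last step of Proposition \ref{P:gauss}. When the determinant is even, our argument does not exclude that the coefficient $c_\chi$ of the dominant character vanishes.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AMU} J.~E. Andersen, G.~Masbaum, K.~Ueno, \emph{Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc. 141 (2006).

\bibitem{BB} G.~Band, P.~Boyland, \emph{The Burau estimate for the entropy of a braid}, Algebr. Geom. Topol. 7 (2007).

\bibitem{BBJ} D.~Ben-Zvi, A.~Brochier, D.~Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. 11 (2018).

\bibitem{BCGP} C.~Blanchet, F.~Costantino, N.~Geer, B.~Patureau-Mirand, \emph{Non semi-simple TQFTs, Reidemeister torsion and Kashaev's invariants}, Adv. Math. 301 (2016), arXiv:1404.7289.

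\bibitem{BPS} C.~Blanchet, M.~Palmer, A.~Shaukat, \emph{Heisenberg homology on surface configurations}, arXiv:2109.00515.

\bibitem{CCGLS} D.~Cooper, M.~Culler, H.~Gillet, D.~Long, P.~Shalen, \emph{Plane curves associated to character varieties of $3$-manifolds}, Invent. Math. 118 (1994).

\bibitem{CL} F.~Costantino, T.~T.~Q. L\^e, \emph{Stated skein algebras of surfaces}, J. Eur. Math. Soc. 24 (2022).

\bibitem{CM} F.~Costantino, J.~Murakami, \emph{On the $SL(2,\C)$ quantum $6j$-symbols and their relation to the hyperbolic volume}, Quantum Topol. 4 (2013).

\bibitem{DM} M.~De Renzi, J.~Martel, \emph{Homological construction of quantum representations of mapping class groups}, arXiv:2212.10940.

\bibitem{De} R.~Detcherry, \emph{The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel}, arXiv:2603.29397.

\bibitem{Du} N.~Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).

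\bibitem{EJ} J.~K. Egsgaard, S.~F. J{\o}rgensen, \emph{The homological content of the Jones representations at $q=-1$}, J. Knot Theory Ramifications 25 (2016).

\bibitem{FLP} A.~Fathi, F.~Laudenbach, V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Fr} S.~Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped $3$-manifolds}, Int. Math. Res. Not. (2004).

\bibitem{GL} S.~Garoufalidis, T.~T.~Q. L\^e, \emph{Asymptotics of the colored Jones function of a knot}, Geom. Topol. 15 (2011).

\bibitem{GLPS} N.~Geer, A.~D. Lauda, B.~Patureau-Mirand, J.~Sussan, \emph{A Hermitian TQFT from a non-semisimple category of quantum $\slt$-modules}, Lett. Math. Phys. 112 (2022).

\bibitem{Gu} S.~Gukov, \emph{Three-dimensional quantum gravity, Chern--Simons theory, and the A-polynomial}, Comm. Math. Phys. 255 (2005).

\bibitem{Hai} B.~Ha\"ioun, \emph{Relating stated skein algebras and internal skein algebras}, SIGMA 18 (2022).

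\bibitem{Ha} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).

\bibitem{HPS} M.~Heusener, J.~Porti, E.~Su\'arez, \emph{Regenerating singular hyperbolic structures from Sol}, J. Differential Geom. 59 (2001).

\bibitem{Ho} C.~Hodgson, \emph{Degeneration and regeneration of geometric structures on three-manifolds}, Ph.D. thesis, Princeton, 1986.

\bibitem{Ko} K.~Kozai, \emph{Hyperbolic structures from Sol on pseudo-Anosov mapping tori}, Geom. Topol. 20 (2016).

\bibitem{La} R.~Lawrence, \emph{Homological representations of the Hecke algebra}, Comm. Math. Phys. 135 (1990).

\bibitem{Le} T.~T.~Q. L\^e, \emph{Triangular decomposition of skein algebras}, Quantum Topol. 9 (2018).

\bibitem{LY} T.~T.~Q. L\^e, T.~Yu, \emph{Quantum traces and embeddings of stated skein algebras into quantum tori}, Selecta Math. 28 (2022).

\bibitem{Ma} J.~Martel, \emph{A homological model for $U_q\slt$ Verma modules and their braid representations}, Geom. Topol. 26 (2022).

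\bibitem{Mc} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

\bibitem{MWYY} Y.~Meng, B.~Wu, T.~Yang, Y.~Yang, \emph{On the volume conjectures for Dehn-filled $3$-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.

\bibitem{PW} T.~Pandey, K.~H. Wong, \emph{Generalized Bonahon--Wong--Yang volume conjecture of quantum invariants of surface diffeomorphisms I: the figure eight knot complement}, arXiv:2402.04483.

\bibitem{Sa} R.~Santharoubane, \emph{Limits of the quantum $SO(3)$ representations for the one-holed torus}, J. Knot Theory Ramifications 21 (2012).

\bibitem{Sh} C.~Shen, \emph{The Chen--Yang volume conjecture for long integral fillings of fundamental shadow links}, arXiv:2609.11839.

\bibitem{Sj} J.~Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

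\end{thebibliography}

\end{document}
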